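\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Moduli space of Newton maps of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns the global topology of the moduli space of Newton maps of any degree $d\geq3$. The channels of a Newton map, together with their weights, define a map from the Teichm\"uller space over this moduli space to a complex of weighted arc systems. We show the following.

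$\bullet$ The weight map is surjective and monotone, and its fibers are acyclic. In particular, the Newton maps whose immediate basins all have degree two form a connected set.

$\bullet$ Each fiber has the same compactly supported cohomology as the corresponding fiber for the Newton flow. For the degree two locus, this cohomology is concentrated in dimension $d-2$ and its rank is a Catalan number.

The first result is the counterpart, for Newton's method, of the connectedness of the Mandelbrot set and of its higher degree versions.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a polynomial of degree $d\geq3$ with distinct roots $a_1,\dots,a_d$. Its {\it Newton map}
$$N_P(z)=z-\frac{P(z)}{P'(z)}$$
has a super-attracting fixed point at each root and a repelling fixed point at $\infty$. The conjugacy classes of these maps form a complex orbifold $\mathcal M_d$ of dimension $d-2$.

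The immediate basin $B_i$ of $a_i$ is simply connected, and $N_P$ acts on it as a Blaschke product of some degree $k_i\geq2$. The basin reaches $\infty$ through $k_i-1$ accesses, called {\it channels}. It is through the channels that Newton's method finds the roots from distant starting points. This paper is about the way in which the channels divide up the parameter space.

\subsection{What is known}

\

{\it Dynamical plane.} Channels were studied by Przytycki \cite{P} and by Hubbard, Schleicher and Sutherland \cite{HSS}, who used their widths to find all roots. Pulling back the channels gives the Newton graphs \cite{DMRS,DLSS}. These lead, in every degree, to the classification of post-critically finite Newton maps \cite{LMS}, to the local connectivity of $\partial B_i$ \cite{WYZ}, and to rigidity theorems \cite{DS,RYZ}.

\vspace{4pt}

{\it Parameter space.} The space $\mathcal M_3$ was described by Tan Lei \cite{Tan} and by Roesch, Wang and Yin \cite{RWY}. It consists of one hyperbolic component $\mathcal H$, where some root has two channels, and of a connected chain of closed disks and points. The links of this chain are indexed by Head's angle, which is surjective and monotone. The arguments of \cite{RWY} need a one-dimensional parameter space, and the case $d\geq4$ is left open there. Later work on that case has dealt with the boundedness of individual hyperbolic components \cite{NP,GN}.

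\vspace{4pt}

{\it The Newton flow.} The relaxed Newton map $z-hP/P'$ is an Euler step for the equation $\dot z=-P/P'$, whose phase portrait can be read from the critical values of $P$ and the monodromy \cite{STW}. Flexor and Sentenac \cite{FS} and von Haeseler and Kriete \cite{HK} studied the dependence on $h$ by quasi-conformal methods. Sutherland \cite{Su} proposed to locate the polynomials for which Newton's method fails by means of the flows with saddle connections.

\vspace{4pt}

{\it Polynomial dynamics.} The connectedness locus of degree $d$ polynomials is cell-like, by theorems of Douady and Hubbard \cite{DH} for $d=2$, Branner and Hubbard \cite{BH} for $d=3$, and Lavaurs \cite{L} in general. DeMarco and Pilgrim \cite{DP} proved that the polynomials with prescribed dynamics on the basin of infinity form a connected set.

\subsection{Main results}

The natural connectedness locus for Newton's method is
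$$\mathcal C_d=\{[N_P]\in\mathcal M_d;\ k_1=\dots=k_d=2\},$$
the set where no free critical point lies in an immediate basin. For instance $\mathcal C_3=\mathcal M_3\setminus\mathcal H$.

\begin{thm}\label{main1}
For every $d\geq3$, the set $\mathcal C_d$ is connected.
\end{thm}

This is one case of a theorem about the whole moduli space. Let $\T$ be the Teichm\"uller space of the sphere with marked points $a_1,\dots,a_d,\infty$. A point $x\in\T$ determines a monic polynomial $P_x$, normalized by $a_1=0$ and $a_2=1$, and a Newton map $N_x$. The space $\mathcal M_d$ is the quotient of $\T$ by the mapping classes that fix $\infty$.

An {\it arc} is an isotopy class of simple paths from a root to $\infty$ in the marked sphere. A {\it diagram} is a set of distinct arcs with disjoint representatives, such that every root is the end of at least one arc. A {\it star} is a diagram with exactly $d$ arcs. By Euler's formula a diagram has at most $2d-2$ arcs. It cuts the sphere into disks, so it is contained in only finitely many diagrams. Let $\A$ be the space of diagrams with positive weights on the arcs, adding up to $1$ at each root. We give $\A$ the $\ell^1$ metric, missing arcs having weight zero. It is a locally finite polyhedral complex of dimension $d-2$, whose vertices are the stars.

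The channels of $N_x$ form a diagram. Each channel corresponds to a fixed point of a Blaschke product on the unit circle. If $\lambda$ is the multiplier of this point, we give the channel the {\it weight} $1/(\lambda-1)$; its modulus in the sense of \cite{HSS} is $\pi/\log\lambda$. This defines the {\it weight map} $W:\T\to\A$.

We call a space {\it acyclic} if it is nonempty and its reduced \v Cech cohomology vanishes. An acyclic space is connected.

\begin{thm}\label{main2}
The weight map $W:\T\to\A$ is continuous, surjective and monotone\footnote{That is, its fibers are connected.}. Moreover, for every diagram $\alpha$, each of the following subsets of $\T$ is acyclic:

1. the set of maps whose diagram contains $\alpha$;

2. the set of maps whose diagram equals $\alpha$;

3. the set of maps with diagram $\alpha$ and any prescribed weights;

4. the set of maps with diagram $\alpha$ and any prescribed dynamics on the immediate basins.
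\end{thm}

In the last item one prescribes, for each root, a Blaschke product with a critical fixed point at $0$, whose fixed points on the circle are labeled in cyclic order by the arcs of $\alpha$ at this root.

For $d=3$ the complex $\A$ is a trivalent tree. Over each open edge lies a lift of $\mathcal H$. Over each vertex lie three copies of the chain of \cite{RWY}, joined at the Newton map of $z^3-1$. In higher degree the fibers contain renormalizations with several critical points, and no model for them is used below.

In contrast with the polynomial case, the fibers are in general unbounded. Their cohomology at infinity turns out to be governed by the Newton flow. The flow lines running between $\infty$ and the roots fill finitely many strips in the coordinate $\log P$. The heights of these strips, divided by $2\pi$, define a second map $W_0:\T\to\A$.

\begin{thm}\label{main3}
For every $w\in\A$, the spaces $W^{-1}(w)$ and $W_0^{-1}(w)$ have isomorphic compactly supported cohomology. If $w$ is a star, then $H_c^q(W^{-1}(w))=0$ for $q\neq d-2$, and $H_c^{d-2}(W^{-1}(w))$ is free of rank
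$$\frac1d\binom{2d-2}{d-1}.$$
\end{thm}

Thus each component of the lift of $\mathcal C_d$ to $\T$ has the cohomology, with and without compact supports, of the open cone over the complex of noncrossing partitions. It has three ends if $d=3$ and one end if $d\geq4$. These results are cohomological: we do not prove that the fibers have trivial shape.

\subsection{Organization of the paper}

Section \ref{s-channels} defines the weights for the relaxed Newton maps and proves their continuity.

We change the step size and the Blaschke products by the classical surgery on attracting basins \cite{Mc,Mi}, and we also use the stretching of Branner and Hubbard \cite{BH}. Such operations need not be continuous in the parameter. Section \ref{s-approx} shows that they can always be approximated by continuous maps. Section \ref{s-transport} deduces that cohomology does not depend on the Blaschke products.

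Section \ref{s-flow} shows that the weights converge to those of the flow as $h\to0$, uniformly on all of $\T$. This gives the first item of Theorem \ref{main2}.

To pass from these open sets to the fibers, we must know that roots do not collide under stretching. In Section \ref{s-depth} we bound a combinatorial invariant, the {\it depth}, on compact sets of maps, and show that bounded depth prevents collisions.

The theorems are proved in Sections \ref{s-proof} and \ref{s-infinity}. Neither puzzles nor Thurston's theorem are needed.

\subsection{Notations}

\

$\D_r$: the disk $\{|z|<r\}$, with $\D=\D_1$.

$d_U$: the hyperbolic distance of curvature $-1$ in a domain $U$.

$\phi\cdot x$: the point of $\T$ obtained by following the marking of $x$ with a homeomorphism $\phi$. Quasi-conformal maps of $\Ch$ always fix $0,1,\infty$.

$H^*$, $H^*_c$: \v Cech cohomology without and with compact supports, with coefficients in $\Z$ unless stated otherwise. See \cite{Br} for their standard properties.

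\section{Channels and their weights}\label{s-channels}

\subsection{Blaschke models}

For $x\in\T$ and $h\in(0,1]$, let
$$N_{x,h}(z)=z-hP_x(z)/P_x'(z).$$
The roots have multiplier $1-h$, and the only other fixed point is the repelling point $\infty$. Conversely, a rational map $g$ of degree $d$ that fixes $\infty$ and has $d$ finite fixed points of multiplier $1-h$ is of this form, as one sees from the partial fractions of $1/(z-g(z))$.

A rational map with only one weakly repelling fixed point has connected Julia set \cite{Sh}. Hence there are Riemann maps $\psi_i:(\D,0)\to(B_i,a_i)$. We call the Blaschke products $b_i=\psi_i^{-1}N_{x,h}\psi_i$ the {\it models} of $N_{x,h}$. If $b$ is one of them, then $(z+b)/(z-b)$ has positive real part in $\D$ and is imaginary on the circle. Therefore
\begin{equation}\label{herglotz}
\frac{z+b(z)}{z-b(z)}=\frac{2-h}{h}\sum_{\xi}w_\xi\,\frac{\xi+z}{\xi-z},\qquad
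w_\xi=\frac{h}{2-h}\cdot\frac1{b'(\xi)-1},
\end{equation}
where $\xi$ runs over the fixed points of $b$ on the circle. The {\it weights} $w_\xi$ are positive and add up to $1$. Conversely, every $h\in(0,1]$ and every probability measure $\sum w_\xi\delta_\xi$ with $k-1$ atoms define by \eqref{herglotz} a Blaschke product of degree $k$. Weak convergence of the measures corresponds to locally uniform convergence in $\D$.

The image under $\psi_i$ of the radius ending at a fixed point $\xi$ lands at $\infty$. Indeed, $d_{B_i}(z,N_{x,h}(z))$ is bounded along it, so it accumulates only at fixed points in $\partial B_i$. The resulting arc is the {\it channel} of $\xi$. Between any two channels of a root there is another root. For $h=1$ this is a theorem of R\"uckert and Schleicher \cite{RS}. The general case reduces to it by the surgery that replaces each $b_i$ by a power map and changes nothing outside a compact subset of $B_i$ \cite{Mc,Mi}. So distinct channels are distinct arcs, and we obtain maps $W_h:\T\to\A$ with $W_1=W$.

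\begin{lem}\label{test}
Let $\sigma$ be a path in $B_i$ from $a_i$ to $\infty$. Suppose that $d_{B_i}(z,N_{x,h}(z))\leq\ell$ along a tail of $\sigma$. Then $\sigma$ is homotopic to a channel, whose fixed point satisfies $\log b_i'(\xi)\leq\ell$.
\end{lem}

\begin{proof}
The path $\psi_i^{-1}\sigma$ lands at a point $\xi$, and $\sigma$ defines the same access to $\infty$ as the radius ending at $\xi$. The bound forces $b_i(\xi)=\xi$. Finally,
$d_\D(z,b_i(z))\geq d_\D(0,z)-d_\D(0,b_i(z))$, and the right side tends to $\log b_i'(\xi)$ as $z\to\xi$.
\end{proof}

\begin{lem}\label{cont}
Let $(x_n,h_n)\to(x,h)$ in $\T\times(0,1]$, and normalize the Riemann maps to have positive derivative at $0$. Then the Riemann maps and the models converge locally uniformly, and $W_{h_n}(x_n)\to W_h(x)$. For every channel of $N_{x,h}$, the corresponding fixed points on the circle converge.
\end{lem}

\begin{proof}
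Write $N_n$ and $N$ for the maps, and $B_i^n,\psi_i^n,b_i^n$ for the objects attached to $N_n$. Compact subsets of $B_i$ lie in $B_i^n$ for large $n$, and every point of $\partial B_i$ is a limit of points of the Julia sets of $N_n$. Carath\'eodory's kernel theorem gives the first assertion.

Let $g_n$ and $g$ be the inverse branches fixing $\infty$. They are uniform contractions of a fixed neighborhood $D$ of $\infty$. Fix a channel $\gamma$ of $N$, with fixed point $\xi$ and multiplier $\lambda$, and let $\eps>0$. In a linearizing coordinate at $\xi$, the disk becomes a half-plane. Take a fundamental segment of the ray normal to its boundary, and a large truncated sector around this segment. In this way we find a path $\sigma$ from a point $z_0$ to $g(z_0)$, and a domain $U\Subset B_i\cap D$, such that $d_U(z,N(z))<\log\lambda+\eps$ on $\sigma$.

For large $n$ we have $U\subset B_i^n$, and the same bound holds for $N_n$ on a nearby path $\sigma_n$ from $z_0$ to $g_n(z_0)$. Consecutive domains $g_n^m(U)$ overlap, so they all lie in $B_i^n$. By Lemma \ref{test}, the path $\bigcup_m g_n^m(\sigma_n)$ is the tail of a channel of $N_n$ with multiplier at most $\lambda e^\eps$. This channel is the arc $\gamma$, since a fixed path from $a_i$ to $z_0$ in $B_i$ persists.

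Thus the weight of each arc is lower semi-continuous. The total weight is always $d$, so $W_{h_n}(x_n)\to W_h(x)$.

The pieces $(\psi_i^n)^{-1}g_n^m(\sigma_n)$ have bounded hyperbolic length. By the Schwarz lemma, $1-|b_i^n(z)|\geq c(1-|z|)$ for $|z|\geq1/2$, with $c>1$ independent of $n$. So the Euclidean lengths of the pieces decay geometrically in $m$, uniformly in $n$. Each piece converges as $n\to\infty$, hence so does the landing point.
\end{proof}

\subsection{The strata}

Let $\alpha$ be a diagram with $k_i-1$ arcs at $a_i$. Let $\Delta_\alpha\subset\A$ be the set of its weights. Let $\Theta_\alpha$ be the set of choices, for each $i$, of $k_i-1$ positive angles with sum $2\pi$, one for each pair of consecutive arcs at $a_i$. Both sets are products of open simplices. By \eqref{herglotz}, the convex set
$$\B_\alpha=(0,1]\times\Delta_\alpha\times\Theta_\alpha$$
parameterizes the possible models, up to rotation. To remove the rotations, we choose one arc of $\alpha$ at each root and put its fixed point at $1$.

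Let $Z_\alpha\subset\T\times(0,1]$ be the set of maps with diagram $\alpha$, and let $\pi_\alpha:Z_\alpha\to\B_\alpha$ record the models. For $E\subset\B_\alpha$ we write $Z(E)=\pi_\alpha^{-1}(E)$. By Lemma \ref{cont}, the map $\pi_\alpha$ is continuous, and $Z(E)$ is closed in $\T\times(0,1]$ when $E$ is compact. By the same lemma, the set
$$\V_\alpha(h)=\{x\in\T;\ \text{the diagram of $N_{x,h}$ contains }\alpha\}$$
is open.

\section{Approximate straightening}\label{s-approx}

A Beltrami coefficient spread over the basins need not depend continuously on the parameter, because the basins can jump. We restore continuity by letting the coefficient fade out slowly along backward orbits. The faded coefficient is still almost invariant.

Let $Y$ be a locally compact separable metric space, and let $x:Y\to\T$ and $\kappa:Y\to[0,1)$ be continuous.

\begin{defi}
An {\rm admissible family} consists of quasi-regular maps $F_y:\Ch\to\Ch$ of degree $d$, continuous in $(y,z)$ and fixing $\infty$ and the roots of $P_{x(y)}$, and of Beltrami coefficients $\mu_y$, such that:

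(a) the set $\mathcal O$ of pairs $(y,z)$ for which $F_y^m(z)$ tends to a root is open, and the convergence is locally uniform on $\mathcal O$;

(b) for $y'$ near $y$, the maps $F_{y'}$ are holomorphic outside a fixed compact subset of the basin $\mathcal O_y=\{z;(y,z)\in\mathcal O\}$;

(c) $F_y^*\mu_y=\mu_y$ and $|\mu_y|\leq\kappa(y)$; the coefficient $\mu_y$ vanishes outside $\mathcal O_y$; and $\mu_{y'}\to\mu_y$ in measure on compact subsets of $\mathcal O_y$ as $y'\to y$.
\end{defi}

A {\it straightening} of $F_y$ is a quasi-conformal map $\phi$ such that $\phi F_y\phi^{-1}$ is rational, $|\mu_\phi|\leq\kappa(y)$, and $\mu_\phi=\mu_y$ on $\mathcal O_y$. We do not ask $\phi$ to be conformal elsewhere. Put
$$S(y)=\{\phi\cdot x(y);\ \phi\text{ is a straightening of }F_y\}.$$
This set is nonempty. Recall that if $K$-quasi-conformal maps converge uniformly, and their Beltrami coefficients converge in measure on an open set, then on this set the limit coefficient is the coefficient of the limit map. It follows that $S(L)=\bigcup_{y\in L}S(y)$ is compact for every compact $L\subset Y$.

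\begin{lem}\label{approx}
Let $O\subset Y\times\T$ be an open set containing $\{y\}\times S(y)$ for all $y$. Then there is a continuous map $R:Y\to\T$ with graph in $O$, such that $R(y)=x(y)$ whenever $\mu_y=0$. The Teichm\"uller distance from $x(y)$ to $R(y)$ is bounded in terms of $\kappa(y)$.
\end{lem}

\begin{proof}
Choose a continuous function $\eta:Y\times\Ch\to[0,1]$ that vanishes near the graphs of the roots and equals $1$ outside $\mathcal O$. Put
$$\tau_y(z)=\sum_{m\geq0}\eta(y,F_y^m(z)).$$
This function of $(y,z)$ is lower semi-continuous. It is finite and continuous on $\mathcal O$, and infinite elsewhere. So it is continuous as a map to $[0,\infty]$. On $\mathcal O$ it satisfies $|\tau_y\circ F_y-\tau_y|\leq1$.

For $\eps>0$, let $\mu_{y,\eps}=e^{-\eps\tau_y}\mu_y$. This coefficient is continuous in measure as a function of $(y,\eps)$: on compact subsets of the basin we use (c), and on the rest of the sphere the factor $e^{-\eps\tau_y}$ is uniformly small. Hence the solution $\phi_{y,\eps}$ of the Beltrami equation and the point $R(y,\eps)=\phi_{y,\eps}\cdot x(y)$ depend continuously on $(y,\eps)$.

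Locally uniformly in $y$, we have
$$\|F_y^*\mu_{y,\eps}-\mu_{y,\eps}\|_\infty=O(\eps).$$
Where $F_y$ is holomorphic, this follows from $|e^{-\eps\tau_y\circ F_y}-e^{-\eps\tau_y}|\leq\eps$. On the compact set in (b), the function $\tau_y$ is bounded, so $\mu_{y,\eps}-\mu_y=O(\eps)$ at both $z$ and $F_y(z)$.

Now let $y_n\to y$ and $\eps_n\to0$, and let $\phi$ be a limit of the maps $\phi_n=\phi_{y_n,\eps_n}$. The dilatations of $\phi_nF_{y_n}\phi_n^{-1}$ tend to $1$, so $\phi F_y\phi^{-1}$ is rational. Also $\mu_\phi=\mu_y$ on $\mathcal O_y$. Thus $\phi$ is a straightening of $F_y$.

It follows that every point of $Y$ has a neighborhood on which $(y,R(y,\eps))\in O$ for all sufficiently small $\eps$. A partition of unity gives a positive continuous function $\eps(y)$ such that $R(y)=R(y,\eps(y))$ has the required properties.
\end{proof}

\section{Changing the models}\label{s-transport}

\begin{pro}\label{transport}
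Let $Q\subset\B_\alpha$ be compact and convex, and let $q\in Q$. Then restriction from $Z(Q)$ to $Z(q)$ is an isomorphism in $H^*$ and in $H_c^*$.
\end{pro}

\begin{proof}
We first assume that $Q$ lies in a small neighborhood of a given point of $\B_\alpha$, with models $b_i^0$. Choose $r_0<r_1<r_2<1$ so that, for all $i$, the critical values of $b_i^0|_\D$ lie in $\D_{r_0}$, and
$$(b_i^0)^{-1}(\overline\D_{r_0})\subset\D_{r_1},\qquad b_i^0(\overline\D_{r_2})\subset\D_{r_1}.$$
Let $\chi$ be a smooth cut-off function, equal to $1$ on $\D_{r_1}$ and to $0$ outside $\D_{r_2}$.

Let $Y=Z(Q)\times[0,1]$. For $y=(x,h,t)$, let $b_i$ be the models of $N_{x,h}$. Let $\tilde b_i$ be the Blaschke products with parameter
$$q(y)=(1-t)\pi_\alpha(x,h)+tq,$$
and let $h(y)$ be the first coordinate of $q(y)$. We define $F_y$ by replacing $b_i$, in the coordinate $\psi_i$, with
\begin{equation}\label{surgery}
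c_i=b_i+\chi\cdot(\tilde b_i-b_i).
\end{equation}
If the neighborhood is small, then $c_i$ is $C^1$-close to $b_i^0$, which has no critical point in $\{r_1\leq|z|\leq r_2\}$. So $F_y$ is quasi-regular, with a uniform bound on the dilatation. Every orbit meets these annuli at most once, and $F_y$ has the same basins as $N_{x,h}$. Let $\mu_y$ be the invariant coefficient on the basins that vanishes near the roots. By Lemma \ref{cont} this is an admissible family, with constant $\kappa$.

On $\D_{r_1}$ we have $c_i=\tilde b_i$, and both maps are unbranched coverings of the same degree over $\D\setminus\D_{r_0}$. By successive lifting, the identity of $\D_{r_0}$ extends to a quasi-conformal conjugacy from $c_i$ to $\tilde b_i$ on $\D$, whose Beltrami coefficient is $\psi_i^*\mu_y$. This conjugacy is continuous in $t$ and is the identity for $t=0$, so it respects the labels of the fixed points. Hence every straightening of $F_y$ gives a relaxed Newton map with diagram $\alpha$ and models $\tilde b_i$. In other words,
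$$S(y)\times\{h(y)\}\subset Z(q(y)).$$

Let $(O,O')$ be a neighborhood of the pair $(Z(Q),Z(q))$ in $\T\times(0,1]$. By Lemma \ref{approx} we can choose $R$ so that $y\mapsto(R(y),h(y))$ is a homotopy in $O$ from the inclusion of $Z(Q)$ to a map into $O'$. This homotopy is stationary on $Z(q)$. So the restriction $H^*(O,O')\to H^*(Z(Q),Z(q))$ is zero. Every \v Cech class extends to some neighborhood, hence $H^*(Z(Q),Z(q))=0$. The homotopy moves points by a bounded Teichm\"uller distance, so it is proper. The same argument with closed neighborhoods gives $H_c^*(Z(Q),Z(q))=0$.

In general, suppose that a hyperplane cuts $Q$ into $Q_1$ and $Q_2$. If the proposition holds for $Q_1$, $Q_2$ and $Q_1\cap Q_2$, with all base points, then it holds for $Q$ by the Mayer--Vietoris sequence. Finitely many cuts and induction on the dimension reduce us to the first case.
\end{proof}

\begin{cor}\label{cor}
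Let $E\subset\B_\alpha$ be locally closed.

1. If $E$ is convex and $q\in E$, then $H^*(Z(E))\cong H^*(Z(q))$.

2. If $H_c^*(E;G)=0$ for every abelian group $G$, then $H_c^*(Z(E))=0$. This is the case if $E$ is homeomorphic to a product $E'\times[0,1)$.

3. The homology of $\V_\alpha(h)$ does not depend on $h\in(0,1]$.

4. Let $O\subset\V_\alpha(h)$ be open. Suppose that for each diagram $\beta\supset\alpha$, the maps in $O$ with diagram $\beta$ are those whose models lie in some nonempty open convex subset of $\{h\}\times\Delta_\beta\times\Theta_\beta$. Then $H_*(O)\to H_*(\V_\alpha(h))$ is an isomorphism.
\end{cor}

\begin{proof}
1. Exhaust $E$ by compact convex sets containing $q$. The resulting inverse system of cohomology groups is constant.

2. The stalk of the sheaf $R^p(\pi_\alpha)_!\Z$ at $q$ is $H_c^p(Z(q))$. By Proposition \ref{transport} this sheaf is constant. So the Leray spectral sequence with compact supports of $Z(E)\to E$ vanishes.

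For the remaining items, note that $H_c^*$ vanishes on a space with a finite filtration by closed subsets if it vanishes on each successive difference. We filter by the number of channels, and so we can argue one diagram at a time.

3. Let $h<1$, and let $\V$ be the union of the sets $\V_\alpha(t)\times\{t\}$ for $h\leq t\leq1$. By item 2, the complement in $\V$ of either end slice has $H_c^*=0$. So
$H_c^*(\V_\alpha(h))\cong H_c^*(\V)\cong H_c^*(\V_\alpha(1))$.
Both slices are open in the oriented manifold $\T$, and we conclude by Poincar\'e duality.

4. The inclusion of one nonempty open convex set in another is an isomorphism in $H_c^*(\,\cdot\,;G)$. So item 2 applies to their difference, and $H_c^*(\V_\alpha(h)\setminus O)=0$. We conclude again by Poincar\'e duality.
\end{proof}

\section{The Newton flow}\label{s-flow}

The form $dP/P$ gives the sphere a flat structure with local coordinate $\log P$. The flow lines are the horizontal lines. Those that avoid the zeros of $P'$ join a root to $\infty$, and they fill finitely many strips $\R\times(0,H)$. The heights of the strips at a root add up to $2\pi$. By the Gauss--Bonnet formula there is no zero of $P'$ between two isotopic flow lines, so distinct strips give distinct arcs. Giving each strip the weight $H/2\pi$, we obtain the map $W_0:\T\to\A$.

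\begin{pro}\label{uniform}
As $h\to0$, the maps $W_h$ converge to $W_0$ uniformly on $\T$.
\end{pro}

\begin{proof}
Fix $\delta>0$. All constants below depend only on $\delta$ and $d$. Consider a strip of height $H>6\delta$, and let $\Psi:\R\times(0,H)\to\C$ be its univalent parameterization, so that $\Psi'=(P/P')\circ\Psi$. Write $\Sigma_\delta=\R\times(\delta,H-\delta)$, and put
$$t_i=\frac{\Psi'}{\Psi-a_i},\qquad\text{so that}\qquad \sum_it_i=1.$$
By Koebe's theorem, $|t_i|\leq4/\delta$ on $\Sigma_\delta$. For small $h$ and $\zeta\in\Sigma_\delta$, the same theorem shows that $N_{x,h}(\Psi(\zeta))=\Psi(\zeta)-h\Psi'(\zeta)$ equals $\Psi(\zeta+D(\zeta))$ with $|D(\zeta)|\leq2h$. Comparing the values of $P$, we get $D=\sum_i\log(1-ht_i)$. Hence
\begin{equation}\label{drift}
D=-h+O(h^2),\qquad|\im D|\leq Ch^2\sum_i|\im t_i|.
\end{equation}

The integral of $|\im t_i|$ along a horizontal line is the total variation of $\arg(z-a_i)$ along a flow line. A flow line lies on a real algebraic curve $\im(e^{-i\theta}P)=0$ of degree $d$. Almost every straight line through $a_i$ meets it at most $d$ times, so the total variation is at most $\pi d$. Thus $|\im t_i|$ has bounded integral over the strip. As $\im t_i$ is harmonic, the mean value inequality gives
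$$\sum_{m\in\Z}\ \sup\{|\im t_i(\zeta)|;\ \zeta\in\Sigma_\delta,\ m\leq\re\zeta\leq m+1\}\leq C.$$

An orbit in $\Sigma_\delta$ spends $O(1/h)$ steps over each unit interval. By \eqref{drift}, its total vertical displacement is $O(h)$. So for small $h$, the orbits starting in $\Sigma_{2\delta}$ never leave $\Sigma_\delta$, and they converge to the root. Therefore $\Psi(\Sigma_{2\delta})$ lies in the immediate basin.

On the central line of $\Sigma_{2\delta}$, the hyperbolic distance from $\zeta$ to $\zeta+D(\zeta)$ is $\pi h/(H-4\delta)+O(h^2)$. By Lemma \ref{test} and \eqref{herglotz}, this line is a channel of weight at least $(H-4\delta)/2\pi-O(h)$. There are at most $2d-2$ strips, and both $W_h$ and $W_0$ have total weight $d$. Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

In particular $W_0$ is continuous. For $h\in[0,1]$, let $\V_\alpha^c(h)$ be the set of $x$ such that $W_h(x)$ gives weight greater than $c$ to every arc of $\alpha$.

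\begin{lem}\label{flat}
If $0<c<1/(d-1)$, then $\V_\alpha^c(0)$ is contractible.
\end{lem}

\begin{proof}
Let $w^0\in\Delta_\alpha$ give equal weights to the arcs at each root. These weights are at least $1/(d-1)$. For each $\gamma\in\alpha$ take a strip $\R\times[0,2\pi w^0_\gamma]$. Glue the negative halves of the boundary lines according to the cyclic orders at the roots, and the positive halves according to the cyclic order at $\infty$. We obtain a flat sphere with one cone point for each face of $\alpha$. Its form $d\zeta$ has residue $1$ at each root, so it is $dP/P$ for a point $x_\alpha\in\V_\alpha^c(0)$.

Let $x\in\V_\alpha^c(0)$, $w=W_0(x)$ and $0<t\leq1$. Multiply the flat coordinate of $x$ by $t$. Then stretch each strip of $\alpha$ vertically until its weight is $tw_\gamma+(1-t)w_\gamma^0$. The new form again has residue $1$ at each root. So we get a point $x_t\in\V_\alpha^c(0)$, with $x_1=x$ and $W_0(x_t)=tw+(1-t)w^0$. Almost every point of the sphere lies on a flow line whose arc is locally constant in $x$. Hence the Beltrami coefficient of this deformation is continuous in measure, and $x_t$ is continuous in $(x,t)$.

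It remains to see that $x_t\to x_\alpha$ as $t\to0$, locally uniformly in $x$. Fix a small $\eps>0$. For small $t$, all cone points of $x_t$ have horizontal coordinate $t\log|P_x|$ in $(-\eps,\eps)$. Outside this range, both $x_t$ and $x_\alpha$ consist of $d+1$ half-cylinders, on which the strips of $\alpha$ occupy the same positions up to $O(t)$. So the complement in $x_\alpha$ of the $2\eps$-neighborhoods of the cone points embeds in $x_t$ with dilatation $1+O(t/\eps)$, preserving the central lines of the strips of $\alpha$. Let $t\to0$ and then $\eps\to0$. Any limit of these embeddings is univalent outside a finite set and fixes $0,1,\infty$, so it is the identity. Thus the roots and the arcs of $\alpha$ converge, and $x_t\to x_\alpha$.
\end{proof}

\begin{thm}\label{open}
For every diagram $\alpha$ and every $h\in(0,1]$, the set $\V_\alpha(h)$ is acyclic.
\end{thm}

\begin{proof}
Let $c=1/(4d)$. For small $h$, Proposition \ref{uniform} gives
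$$\V_\alpha^{2c}(h)\subset\V_\alpha^c(0)\subset\V_\alpha(h).$$
The composite inclusion is a homology isomorphism by Corollary \ref{cor}(4), and the middle set is contractible. So the manifold $\V_\alpha(h)$ has the homology of a point. By Corollary \ref{cor}(3), the same holds for all $h$.
\end{proof}

\section{Depth and compactness}\label{s-depth}

From now on we fix a diagram $\alpha$, with $k_i-1$ arcs at $a_i$. In this section and the next, $h=1$.

\subsection{Fixed rays}

If $N_x$ has local degree $k_i$ at $a_i$, then $k_i-1$ fixed rays leave $a_i$ in the B\"ottcher coordinate. Such a ray is {\it unbroken} if it can be continued indefinitely by pulling back, without meeting a critical point. It then lands at $\infty$.

Let $\U_\alpha\subset\T$ be the set of maps that have local degree $k_i$ at $a_i$ for all $i$, and whose fixed rays are unbroken and form the diagram $\alpha$. These maps may have further critical points in their immediate basins, and further channels.

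For $r\in(0,1)$ and small $\eta>0$, consider the star-shaped domain
$$G_i(r,\eta)=\D_r\cup\{\omega e^{-\zeta};\ \omega^{k_i-1}=1,\ |\arg\zeta|<\eta,\ \re\zeta\leq-\log r\}.$$

\begin{lem}\label{stable}
Let $L\subset\U_\alpha$ be compact. The closed fixed rays, with their B\"ottcher parameterizations, move continuously over $L$. There are $r$ and $\eta$ such that for all maps in $L$, the inverse B\"ottcher maps extend to locally injective holomorphic maps $u_i:G_i(r,\eta)\to B_i$, which tend to $\infty$ at the points $\omega$.
\end{lem}

\begin{proof}
The statement is local. For a given map, $u_i$ extends to a neighborhood of any compact part of a fixed radius. Take this part so long that its image contains a fundamental segment of the ray in a linearizing neighborhood of $\infty$. This extension persists, and varies continuously, for nearby maps of $L$. The contracting inverse branch at $\infty$ then extends it to a cone at $\omega$.
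\end{proof}

By the Schwarz lemma, the existence of these extensions gives a constant $C=C(r,\eta,d)$ such that
\begin{equation}\label{step}
d_{B_i}(z,N_x(z))\leq C\quad\text{for all $z$ on the fixed rays of $a_i$.}
\end{equation}

The next lemma detects unbroken rays from the weights.

\begin{lem}\label{unbroken}
For each $k\geq2$ there is $\eps_0>0$ with the following property. Let $b$ be a finite Blaschke product with a zero of order $k$ at $0$. Suppose that $k-1$ of its fixed points on the circle have total weight greater than $1-\eps_0$. Then the fixed rays of $b$ are unbroken and land at these points.
\end{lem}

\begin{proof}
Consider a sequence $b_n$ of such maps for which the total weight tends to $1$. A limit of the measures in \eqref{herglotz} has at most $k-1$ atoms. So a limit of $b_n$ is a Blaschke product of degree at most $k$, with a zero of order at least $k$. After passing to a subsequence and rotating, $b_n\to z^k$. Each of the distinguished fixed points $\xi_n$ then has weight tending to $1/(k-1)$, and multiplier $\lambda_n\to k$.

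Let $\Lambda_n:\{\re\zeta>0\}\to\D$ be the linearizing map at $\xi_n$. Thus $\Lambda_n(0)=\xi_n$ and $\Lambda_n(\lambda_n\zeta)=b_n(\Lambda_n(\zeta))$. We scale it so that $|\Lambda_n(1)|=1/2$. Any limit $\Lambda$ satisfies $\Lambda(k\zeta)=\Lambda(\zeta)^k$. It has no zero, since the order of a zero would be divisible by all powers of $k$. So $v=-\log|\Lambda|$ is positive and harmonic, with $v(k\zeta)=kv(\zeta)$. By the Herglotz representation, $v$ is a multiple of $\re\zeta$. Hence $\Lambda(\zeta)=\omega2^{-\zeta}$, with $\omega^{k-1}=1$.

The B\"ottcher coordinates of $b_n$ converge to the identity locally uniformly in $\D$. So for large $n$, a fundamental segment of one fixed ray is of the form $\Lambda_n(\sigma_n)$. Here $\sigma_n$ is a path close to $[1,k]$, from a point $\zeta_n$ to $\lambda_n\zeta_n$, on which $\Lambda_n'\neq0$. The paths $\Lambda_n(\lambda_n^{-m}\sigma_n)$, $m\geq1$, continue this ray to $\xi_n$. By the chain rule they contain no critical point of $b_n$. So each of the $k-1$ distinguished points receives an unbroken fixed ray, and this accounts for all the fixed rays.
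\end{proof}

\subsection{The depth}

Let $f$ be the Newton map of a point of $\U_\alpha$, and let $\Gamma=\Gamma(f)$ be the union of its closed fixed rays. Then $f$ maps $\Gamma$ homeomorphically onto itself. Let $\Gamma_j=\Gamma_j(f)$ be the component of $f^{-j}(\Gamma)$ containing $\Gamma$. It is a finite graph, and its complementary components, or {\it faces}, are disks.

Near each point of $\Gamma$ other than a root, $\Gamma_j$ coincides with $\Gamma$, because $f^j$ is locally injective there. Near $a_i$ it consists of $(k_i-1)k_i^j$ equally spaced B\"ottcher radii. For fixed $j$, both descriptions hold in neighborhoods whose size is locally uniform over $\U_\alpha$.

The sectors into which $\Gamma$ divides a neighborhood of $\infty$ are called {\it corners}.

\begin{defi}
The {\rm depth} of $f$ is the least $j$ such that no face of $\Gamma_j$ contains two corners. It is $\infty$ if there is no such $j$.
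\end{defi}

At this level $\Gamma_j\setminus\{\infty\}$ is connected. When the critical orbits in the basins are finite, the finiteness of the depth is known from \cite{DMRS,DLSS,WYZ}. It is observed in \cite{WYZ}, using \cite{RWY}, that levels of this kind cannot be bounded in terms of $d$, even for cubic maps. What we need is a bound that survives perturbation, although $\Gamma_j$ may break at critical points.

We begin with a fixed point count in the spirit of \cite{RS}.

\begin{lem}\label{index}
Let $V$ be a face of $\Gamma_j$ with $m$ corners. Then every $v\in V$ has at most $m$ preimages in $V$, counted with multiplicity.
\end{lem}

\begin{proof}
Remove from $V$ small closed B\"ottcher disks about the roots. Remove also a small closed disk $D$ about $\infty$, with $D\subset\operatorname{int}f(D)$, whose boundary meets each fixed ray once. We are left with a disk $\Omega$ which contains $v$ and its preimages in $V$, and which has no fixed point in its closure. Let $\Phi:\overline\D\to\overline\Omega$ be a Riemann map with $\Phi(0)=v$. We count the solutions $z\in\D$ of
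$$f(\Phi(z))=\Phi(tz),\qquad0\leq t\leq1,$$
as intersections with the diagonal of $\Ch\times\Ch$. For $t=0$ we get the number of preimages of $v$. For $t=1$ we get zero. Up to sign, the difference is the algebraic number of solutions in $\partial\D\times[0,1]$.

The map $f$ sends $\partial\Omega$ outside $\Omega$, except on the $m$ arcs of $\partial D$. Let $I\subset\partial\D$ correspond to one of these arcs. Then $c=\Phi^{-1}f\Phi$ maps $I$ onto a crosscut which separates $I$ from $0$, and it moves both endpoints away from $I$. A solution on $I\times[0,1]$ is a point where $\arg c(z)=\arg z$ modulo $2\pi$. Along $I$, the difference $\arg c(z)-\arg z$ passes from $(-2\pi,0)$ to $(0,2\pi)$. So each of the $m$ arcs contributes $\pm1$.
\end{proof}

\begin{thm}\label{depth}
The depth is bounded on every compact subset of $\U_\alpha$.
\end{thm}

\begin{proof}
Otherwise there are maps $f_n\to f$ in $\U_\alpha$, and two corners which lie in one face $V_j^n$ of $\Gamma_j(f_n)$ for all $j\leq n$. We pass to diagonal subsequences freely. A statement about a given level $j$ is meant for all large $n$.

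\vspace{5pt}

\textbf{Step 1 (A boundary arc of degree one).}
The faces $V_j^n$ decrease with $j$. So we may assume that for $j\geq j_0$ they all have the same $m\geq2$ corners. These corners cut the boundary circuit of $V_j^n$ into $m$ arcs. Each arc is the boundary of one component of $\C\setminus V_j^n$, which we call a {\it block}. The blocks increase with $j$. After increasing $j_0$, we may assume that the number of poles in each block, and the number in its interior, are independent of $j\geq j_0$ and of $n$.

The map $f_n$ sends the boundary circuit of $V_{j+1}^n$ onto that of $V_j^n$ as a covering. Every point of $V_j^n$ has at least as many preimages in $V_{j+1}^n$ as the degree of this covering. By Lemma \ref{index}, the degree is at most $m$. The covering fixes the corners. So it sends the $l$-th arc over the $l$-th arc and $e_l\geq0$ additional full turns, and its degree is $1+\sum e_l$. Hence some $e_l$ vanishes. Now $e_l=0$ exactly when the $l$-th arc of $V_{j+1}^n$ contains no pole. So the same $l$ works for all $j\geq j_0$.

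Let $X_j^n$ be this block and $\sigma_j^n$ its boundary arc. The arc runs from a corner $s$ to a different corner $s'$. We can parameterize these arcs by an interval $[0,\ell]$ so that
$$f_n\circ\sigma_{j+1}^n=\sigma_j^n,$$
and so that $f_n^j\circ\sigma_j^n$ runs through one fixed ray, in its B\"ottcher parameterization, on each unit interval. The integer $\ell$ is bounded in terms of $j_0$. So we may assume that $\ell$ and the list of rays do not depend on $n$. The first and last unit pieces of $\sigma_j^n$ are fixed rays. The remaining part meets $\Gamma(f_n)$ only at roots, since a side of a fixed ray always leads to a corner.

Let $p$ be the number of poles in the block. We claim that
\begin{equation}\label{count}
\#\big(f_n^{-1}(v)\cap X_{j+1}^n\big)=p+\mathbf 1_{X_j^n}(v)\qquad\text{for }v\notin\sigma_j^n,
\end{equation}
counting multiplicities. Indeed, the difference of the two sides is constant by the argument principle. It vanishes for $v$ close to $\infty$ in the corner $s$.

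\vspace{5pt}

\textbf{Step 2 (Passing to the limit).}
For fixed $j$, the paths $\sigma_j^n$ are lifts of uniformly convergent paths by convergent rational maps of the same degree. So they are equicontinuous, and we may assume $\sigma_j^n\to\sigma_j$. Then $f\circ\sigma_{j+1}=\sigma_j$ and $f^j(\sigma_j)\subset\Gamma(f)$. By the local description of $\Gamma_j$, the path $\sigma_j|_{[1,\ell-1]}$ meets $\Gamma(f)$ only at roots, and it does so at the same parameters as $\sigma_j^n$.

These parameters form a finite set which decreases with $j$. So it is a fixed set $T$ for all $j\geq j_1$, where $j_1>j_0$. The set $T$ contains $1$ and $\ell-1$. Call the parameters in $[1,\ell-1]\setminus T$ {\it ordinary}. If $t$ is ordinary and $j\geq j_1$, then
\begin{equation}\label{window}
\text{the orbit of $\sigma_j(t)$ first enters $\Gamma(f)$ at a time in }(j-j_1,\,j].
\end{equation}
All other points of $\sigma_j$ lie in $\Gamma(f)$.

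\vspace{5pt}

\textbf{Step 3 (Visits to the roots).}
For $t\in T$, let $A_j(t)$ be the sector of $V_j^n$ at the root $\sigma_j^n(t)$ through which the arc turns at time $t$. We view it as an interval of B\"ottcher angles, independent of $n$. The map $f$ sends $A_{j+1}(t)$ onto $A_j(t)$.

For $j\geq j_1$, the sector $A_{j+1}(t)$ lies in a sector of $V_j^n$ at the same root. This root belongs to the block $X_j^n$, so that sector is $A_j(\iota(t))$ for some $\iota(t)\in T$. Applying $f$, we see that $\iota$ does not depend on $j$. Moreover $\iota:T\to T$ is non-decreasing. To see this, join a point of $V_{j+1}^n$ to the corner $s$ and to the sectors $A_{j+1}(t)$ by disjoint arcs, and read their cyclic order in $V_j^n$. It follows that every $\iota$-orbit ends at a fixed point.

If $\iota(t)=t$, then $A_{j+1}(t)$ is contained in its own image. So its closure contains a fixed angle, and one of its sides is a fixed ray. This forces $t=1$ or $t=\ell-1$. Both of these parameters are fixed by $\iota$. They are distinct, because a sector of level $j\geq1$ is too narrow to lie between two fixed rays. Put $c(t)=s$ if the $\iota$-orbit of $t$ ends at $1$, and $c(t)=s'$ if it ends at $\ell-1$.

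Let $t\in T$, and let $a_i$ be the root visited at time $t$. We have shown that $A_j(t)$ lies within $O(k_i^{-j})$ of a fixed angle, on the side facing the corner $c(t)$. Let $t'$ be an ordinary parameter close to $t$, and let $e^{-g}$ be the modulus of the B\"ottcher coordinate of $f^j(\sigma_j(t'))$. The number $g$ is large and does not depend on $j$. Between $t$ and $t'$, the path $\sigma_j$ is therefore the image under $u_i$ of a radial segment in $G_i(r,\eta)$, ending at modulus $\exp(-gk_i^{-j})$. By Lemma \ref{stable},
\begin{equation}\label{corner}
\sigma_j(t')\to\infty\ \text{ within the corner }c(t),\quad\text{as }j\to\infty.
\end{equation}

\vspace{5pt}

\textbf{Step 4 (Normal families).}
Let $t$ be ordinary. By \eqref{window}, there is a disk $D$ about $\sigma_{2j_1}(t)$ whose closure avoids $\sigma_{j_1}$, $\sigma_{3j_1}$ and the roots. For large $n$ it meets $\sigma_{2j_1}^n$, and it avoids the boundaries of $X_{j_1}^n$ and $X_{3j_1}^n$. Hence
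$$D\subset X_{3j_1}^n\setminus X_{j_1}^n.$$
By \eqref{count}, each point of $D$ has exactly one preimage in $X_{3j_1+1}^n\setminus X_{j_1+1}^n$. These preimages form a univalent copy of $D$, which again avoids the boundaries of the two blocks. Repeating this, we get for each $q\geq1$ a branch of $f_n^{-q}$ on $D$. It sends $\sigma_{2j_1}^n(t')$ to $\sigma_{2j_1+q}^n(t')$ for $t'$ near $t$.

Letting $n\to\infty$, we obtain branches of $f^{-q}$ on $D$ with the same property for the paths $\sigma_j$. They omit the $d\geq3$ roots, so they form a normal family.

Now let $t_1<t_2$ be consecutive elements of $T$. By \eqref{corner}, $\sigma_j\to\infty$ on a subinterval of $(t_1,t_2)$. By Vitali's theorem, applied along a chain of disks $D$, the convergence holds uniformly on every compact subinterval of $(t_1,t_2)$. The image of such a subinterval avoids $\Gamma(f)$, so for large $j$ it lies in a single corner. By \eqref{corner} again, $c(t_1)=c(t_2)$. Hence $s=c(1)=c(\ell-1)=s'$, a contradiction.
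\end{proof}

\subsection{Bounded depth prevents collisions}

\begin{pro}\label{compact}
Let $K\subset\U_\alpha$ be a set on which the depth is bounded and \eqref{step} holds with a uniform constant. Then $K$ is relatively compact in $\T$.
\end{pro}

\begin{proof}
Let $f_n$ be the Newton maps of a sequence $x_n$ in $K$, of depth at most $j$. We first show that the configurations of roots do not degenerate. If they do, we can apply affine maps and pass to a subsequence so that the roots converge in $\C$, with exactly $m$ of them tending to $0$, where $2\leq m<d$. On a punctured neighborhood of $0$, the maps $f_n$ then converge locally uniformly to a univalent map $z\mapsto(1-1/m)z+O(z^2)$.

Let $v$ lie on a fixed ray of $f_n$, in the basin $B_i$. Choose a root $a\neq a_i$ among those tending to $0$. The basin is simply connected and omits $a$. By \eqref{step} and Koebe's theorem,
\begin{equation}\label{ratio}
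C_1^{-1}|v-a|\leq|f_n(v)-a|\leq C_1|v-a|,
\end{equation}
with $C_1$ independent of $n$ and $v$.

Fix a small $\rho>0$. Suppose that $|z|=\rho$ and $f_n^q(z)\in\Gamma(f_n)$, where $1\leq q\leq j$. Write $f_n^q(z)=f_n(v)$ with $v\in\Gamma(f_n)$. By \eqref{ratio}, both $v$ and $f_n^{q-1}(z)$ lie in a fixed compact annulus about $0$, on which $f_n$ is injective for large $n$. So $f_n^{q-1}(z)=v\in\Gamma(f_n)$. By induction, $z\in\Gamma(f_n)$.

Thus $\Gamma_j(f_n)$ meets the circle $|z|=\rho$ only in the open fixed rays. These rays contain no branch point of $\Gamma_j(f_n)$, and they end at $\infty$. So a simple path between two roots in $\Gamma_j(f_n)\setminus\{\infty\}$ cannot cross the circle. But the circle separates the roots, and $\Gamma_j(f_n)\setminus\{\infty\}$ is connected. This is a contradiction.

After passing to a subsequence, there are therefore mapping classes $g_n$, fixing each marked point, such that $g_n(x_n)$ converges to some $x\in\T$. By \eqref{step} and Lemma \ref{test}, the weights of the arcs of $\alpha$ at $x_n$ are bounded below. Since $W$ is continuous, $g_n(\alpha)$ is contained in the diagram of $x$ for large $n$. A diagram cuts the sphere into disks, so its stabilizer is finite. Hence the $g_n$ take finitely many values, and a subsequence of $x_n$ converges.
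\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{s-proof}

Let $Z^0\subset\T$ be the set of Newton maps with diagram $\alpha$ and models $z^{k_1},\dots,z^{k_d}$. It is the fiber of $\pi_\alpha$ over the point where $h=1$ and, at each root, all weights are equal and all angles are equal. It is closed, and it is contained in $\U_\alpha$. We write $\widetilde H^*$ for reduced cohomology.

\begin{pro}\label{center}
The set $Z^0$ is nonempty. Every compact $K\subset Z^0$ lies in a compact $K'\subset Z^0$ such that the restriction $\widetilde H^*(K')\to\widetilde H^*(K)$ is zero.
\end{pro}

\begin{proof}
We find a compact set with this property first in a neighborhood of $Z^0$, then in $\U_\alpha$, and finally in $Z^0$.

\vspace{5pt}

\textbf{Step 1 (A neighborhood).}
For $\delta>0$, let $\mathcal W$ be the set of $x\in\V_\alpha(1)$ with the following two properties at each root $a_i$. The arcs of $\alpha$ have weights within $\delta$ of $1/(k_i-1)$. The angles between their consecutive fixed points are within $\delta$ of $2\pi/(k_i-1)$. With strict inequalities, this is an open neighborhood of $Z^0$, by Lemma \ref{cont}. The conditions are convex on each $\Delta_\beta\times\Theta_\beta$. By Corollary \ref{cor}(4) and Theorem \ref{open}, the manifold $\mathcal W$ is acyclic.

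Choose nonempty compact polyhedra $L_0\subset L_1\subset L$ in $\mathcal W$, containing $K$, so that both inclusions are zero on reduced homology. By the universal coefficient theorem, the restriction $\widetilde H^*(L)\to\widetilde H^*(L_0)$ is zero. So is $\widetilde H^*(L)\to\widetilde H^*(K)$.

\vspace{5pt}

\textbf{Step 2 (Surgery).}
If $\delta$ is small, then by \eqref{herglotz} the models of all maps in $\mathcal W$ are $C^1$-close to $z^{k_i}$ on $\overline\D_{2/3}$. Perform the surgery \eqref{surgery} with $\tilde b_i=z^{k_i}$, $r_1=1/2$ and $r_2=2/3$. As before, we get an admissible family over $L$. Its dilatation tends to $1$ as $\delta\to0$, and its Beltrami coefficient vanishes over $K$. Put $L'=S(L)$. This is a compact set containing $K$.

A map in $L'$ has local degree $k_i$ at $a_i$. Near the circle, its models are quasi-conformally conjugate to those of a map in $\mathcal W$, with dilatation close to $1$. Such a conjugacy almost preserves the modulus $\pi/\log\lambda$ of the quotient annulus at a fixed point of multiplier $\lambda$. So the arcs of $\alpha$ still carry almost all the weight at each root. If $\delta$ was chosen small enough, depending only on $d$, then $L'\subset\U_\alpha$ by Lemma \ref{unbroken}.

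A class in $\widetilde H^*(L')$ extends to a neighborhood of $L'$. By Lemma \ref{approx}, there is a continuous map from $L$ into this neighborhood which is the identity on $K$. So the restriction of the class to $K$ comes from $L$, and it vanishes. Thus $\widetilde H^*(L')\to\widetilde H^*(K)$ is zero.

\vspace{5pt}

\textbf{Step 3 (Stretching).}
For $0<s\leq1$, let $\ell_s(z)=z|z|^{s-1}$. This map commutes with all power maps. For $(x,s)\in L'\times(0,1]$, place the Beltrami coefficient of $\ell_s$ near each root by means of the B\"ottcher coordinate, and spread it over the basins by $N_x$. With $F_{(x,s)}=N_x$ and $\kappa=(1-s)/(1+s)$, this is an admissible family. In the rest of the proof, $S$ refers to this family.

Let $\phi$ be a straightening for $(x,s)$, and let $r,\eta$ be given by Lemma \ref{stable} for $L'$. The Newton map $\phi N_x\phi^{-1}$ has inverse B\"ottcher maps $\phi\circ u_i\circ\ell_s^{-1}$. They are defined on the domain $\ell_s(G_i(r,\eta))$, which contains both $G_i(r,\eta)$ and $\D_{r^s}$. So this map belongs to $\U_\alpha$ and satisfies \eqref{step} with a uniform constant. Its graph $\Gamma$ is $\phi(\Gamma(N_x))$, so it has the same depth as $N_x$. By Theorem \ref{depth} and Proposition \ref{compact}, the set
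$$\Sigma=S(L'\times(0,1])$$
is relatively compact in $\T$. Put $K'=\overline\Sigma\cap Z^0$. Stretching preserves $Z^0$, so $S(K\times(0,1])\subset K'$.

Suppose that $s_n\to0$, and that points $x_n\in S(L'\times\{s_n\})$ converge to $x$. Write the $i$-th model of $x_n$ as $c_nz^{k_i}+\cdots$. The Schwarz lemma, applied to the inverse B\"ottcher map on $\D_{r^{s_n}}$, gives $|c_n|\geq r^{s_n(k_i-1)}$. Hence $|c_n|\to1$. By Lemma \ref{cont}, the models of $x$ are the maps $z^{k_i}$, so $x$ has exactly as many channels as $\alpha$ has arcs. The weights of the arcs of $\alpha$ stay bounded below, by \eqref{step} and Lemma \ref{test}. So the diagram of $x$ is $\alpha$, and $x\in K'$. In particular $Z^0$ is nonempty.

Finally, take a class in $\widetilde H^*(K')$, and extend it to a neighborhood $O$ of $K'$. By the last paragraph, $S(L'\times\{s\})\subset O$ for some small $s$. Lemma \ref{approx} gives a continuous map
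$$R:(L'\times\{s\})\cup(K\times[s,1])\longrightarrow O$$
which is the inclusion on $K\times\{1\}$. So the inclusion of $K$ in $O$ is homotopic to a map that extends to $L'$. By Step 2, our class restricts to zero on $K$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main2}.}
The continuity of $W$ is part of Lemma \ref{cont}, and item 1 is Theorem \ref{open}.

By Proposition \ref{center}, the set $Z^0$ has an exhaustion by compact sets for which all the restriction maps in reduced cohomology are zero. Both $\varprojlim$ and $\varprojlim^1$ of this system vanish, so $Z^0$ is acyclic. By Corollary \ref{cor}(1), every fiber of $\pi_\alpha$ is acyclic. So is $Z(E)$, for every nonempty locally closed convex $E\subset\B_\alpha$. Taking for $E$ the set $\{1\}\times\Delta_\alpha\times\Theta_\alpha$, the set $\{1\}\times\{w\}\times\Theta_\alpha$, or a point, we obtain items 2, 3 and 4. Item 3 shows that $W$ is surjective and monotone.
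\hfill$\Box$

\vspace{5pt}

\noindent{\it Proof of Theorem \ref{main1}.}
A Newton map lies in $\mathcal C_d$ exactly when its diagram is a star. Any two stars differ by a mapping class fixing $\infty$. So $\mathcal C_d$ is the image in $\mathcal M_d$ of a single fiber of $W$, which is connected.
\hfill$\Box$

\section{Proof of Theorem \ref{main3}}\label{s-infinity}

Let $w\in\Delta_\alpha$. Let $A_c\subset\A$ be the closed ball of radius $c$ about $w$, where $c$ is less than the smallest weight of $w$. This ball meets only the cells $\Delta_\beta$ with $\beta\supset\alpha$. Using rays from $w$, we see that each set $(A_c\setminus\{w\})\cap\Delta_\beta$ is a product with the interval $(0,c]$. By Corollary \ref{cor}(2), applied to one diagram at a time, $H_c^*(W_h^{-1}(A_c\setminus\{w\}))=0$ for $h\in(0,1]$.

The same is true for $h=0$. Indeed, vertical stretching of the strips identifies $W_0^{-1}(\Delta_\beta)$ with the product of $\Delta_\beta$ and one fiber. So for all $h\in[0,1]$, restriction gives an isomorphism
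\begin{equation}\label{ball}
H_c^*(W_h^{-1}(A_c))\cong H_c^*(W_h^{-1}(w)).
\end{equation}

Choose $c$ so that \eqref{ball} holds up to the radius $4c$. For small $h$, Proposition \ref{uniform} gives inclusions of closed sets
$$W_0^{-1}(A_c)\subset W_h^{-1}(A_{2c})\subset W_0^{-1}(A_{3c})\subset W_h^{-1}(A_{4c}).$$
By \eqref{ball}, the composite of any two consecutive inclusions is an isomorphism in $H_c^*$. So the middle inclusion is one too, and $H_c^*(W_h^{-1}(w))\cong H_c^*(W_0^{-1}(w))$. The complement of either end slice in $Z([h,1]\times\{w\}\times\Theta_\alpha)$ has $H_c^*=0$, by Corollary \ref{cor}(2). Hence $H_c^*(W_h^{-1}(w))\cong H_c^*(W^{-1}(w))$. This proves the first assertion.

Now let $w$ be a star. The flow of $P$ has only one strip at each root exactly when all critical values of $P$ lie on one ray from $0$. Multiply $P$ by a constant so that the critical values are positive and the smallest one is $1$. Then change the variable so that $P$ is monic and centered, and the central line of the strip of $a_1$ has asymptotic direction $\pi/d$. This identifies $W_0^{-1}(w)$ with the space of monic centered polynomials whose critical values are real with minimum $1$.

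Dougherty and McCammond \cite{DM} identify the space of monic centered polynomials with critical values in a closed interval with the order complex of the lattice $NC_d$ of noncrossing partitions. The barycentric coordinates at the bottom and at the top of the lattice measure the distances from the critical values to the two ends of the interval. They also show that reparameterizations of the interval lift to homeomorphisms of these spaces of polynomials. Thus $W_0^{-1}(w)$ is homeomorphic to the part of the order complex where the first of these coordinates is zero and the second is positive. This is the open cone over the order complex of the proper part of $NC_d$.

The lattice $NC_d$ is shellable \cite{Bj} and has rank $d-1$. Its M\"obius number is, up to sign, the Catalan number $\frac1d\binom{2d-2}{d-1}$ \cite{K}. So the proper part has the homotopy type of a wedge of this many spheres of dimension $d-3$. For the open cone over a finite complex $X$, the group $H_c^q$ is $\widetilde H^{q-1}(X)$. The theorem follows.
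\hfill$\Box$

\end{document}
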